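\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\hh}{\mathbf H^2}
\newcommand{\bfS}{\mathbf S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ga}{\bm\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincorollary}{Main Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Almost hyperbolic minimal surfaces]{Almost hyperbolic minimal surfaces in spheres: rates of approximation}
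\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate how close the curvature of a closed minimal surface in the unit $n$-sphere can be to a given negative constant $-c$. For every $c$, an error which is a negative power of $n$ is attained, and an error $\exp(-n^2)$ is impossible. For all large $c$, embedded surfaces attain an error of order $\exp(-n^{1/9})$, so the optimal rate is then a stretched exponential.
\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Robert Bryant \cite{bryant}, the curvature of a minimal surface in a round sphere is never a negative constant. Antoine Song \cite{song} found that the constant $-8$ can nevertheless be approached, on average, by closed branched minimal surfaces in spheres of growing dimension. Michele Ancona, Fran\c cois Labourie, Anna Roig-Sanchis and J\'er\'emy Toulisse \cite{ALRT} made this convergence smooth, which settled a question of Shing-Tung Yau \cite{yau}. Riccardo Caniato \cite{caniato} has since constructed negatively curved examples in $\bfS^4$, whose curvature is far from constant.

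The surfaces of \cite{ALRT} come with no rate of convergence, and are not shown to be embedded. Let $n(c,\eps)$ be the least dimension of a unit sphere containing a closed immersed minimal surface whose curvature is everywhere within $\eps$ of $-c$.

\begin{maincorollary}
There are absolute constants $A$ and $c_0$ such that, for every $c>0$ and all small enough $\eps$,
\[(\log 1/\eps)^{1/2}\le n(c,\eps)\le\eps^{-A}\,.\]
If $c\ge c_0$, then moreover $n(c,\eps)\le(\log1/\eps)^{10}$.
\end{maincorollary}

This follows at once from a more precise statement.

\begin{maintheorem}
There are absolute constants $\alpha>0$ and $c_0$ such that the following holds for every $c>0$ and every $n$ large enough in terms of $c$.
\begin{enumerate}
\item There is a closed immersed minimal surface $\Sigma_n$ in $\bfS^n$ whose curvature $\kappa_n$ satisfies, for all $k$,
\[\Vert\kappa_n+c\Vert_{C^k}\le C(c,k)\,n^{-\alpha}\,.\]
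\item If $c\ge c_0$, one can take $\Sigma_n$ embedded, with
\[\Vert\kappa_n+c\Vert_{C^k}\le C(c,k)\exp(-n^{1/9})\,.\]
\item The curvature $\kappa$ of any closed immersed minimal surface in $\bfS^n$ satisfies
\[\sup|\kappa+c|>\exp(-n^2)\,.\]
\end{enumerate}
In the first two items, $\Sigma_n$ is preserved by a finite group of isometries of $\bfS^n$, and the quotient is conformally the $(2,4,6)$ triangle orbifold.
\end{maintheorem}

For $c\ge c_0$ the form of the optimal rate is thus determined, although the exponent is not. For $c<c_0$, a range which contains $c=8$, we obtain neither embeddedness nor a rate better than polynomial.

Here is the idea of the proof. Put $\lambda=2/c$. As in \cite{ALRT}, we work over a triangle orbifold, so that harmonic maps are conformal, and we use induced representations. Instead of minimizing the energy, we maximize an eigenvalue close to $\lambda$ among potentials of mean zero. That extremal eigenvalues produce harmonic maps is a principle going back to Nikolai Nadirashvili \cite{nad}; see \cite{EM,KS} for potentials. The task is to force the maximizer to be small.

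For $c<8$, we do this by showing that the integrated density of states of a periodic potential on $\hh$ has positive second variation at zero. We transfer this to finite dimension by the polynomial method of \cite{CGTV}. For $c\ge8$, we equidistribute a ground state by Hecke operators. When $c$ is large, a single ground state serves for all Hecke operators at once. Their average is then a Riemann sum, which is extremely accurate. The last item is an effective form of Bryant's argument.

\section{Harmonic maps, minimal surfaces and extremal potentials}

Throughout, $\lambda=2/c$ is fixed and constants $C$ may depend on it. The hyperbolic plane $\hh$ has curvature $-1$, and its Laplacian $\Delta$ is nonnegative. The mean of a function $f$ invariant under a cocompact lattice is $\mean f$.

\subsection{The orbifold}
Let $\cO\subset M_2(\mathbb R)$ be a maximal order in the rational quaternion algebra of discriminant $6$, and let $\cO_m$ be the set of its elements of determinant $m$. Let $\Gamma$ be the image of $\cO_1\cup\cO_2\cup\cO_3\cup\cO_6$ in $\mathrm{PSL}(2,\mathbb R)$, and put $X=\Gamma\backslash\hh$. Let $\Gamma(M)$ be the image of $\cO_1\cap(1+M\cO)$. We use the following classical facts.
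\begin{itemize}
\item[(A1)] The group $\Gamma$ is the $(2,4,6)$ triangle group, and contains $\Gamma(1)$ with index $4$ \cite{elkies}. It is a maximal Fuchsian group \cite{sing}.
\item[(A2)] The first nonzero eigenvalue of $\Gamma(M)\backslash\hh$ is at least $3/16$ \cite{JL,selberg}. The injectivity radius tends to infinity with $M$.
\item[(A3)] For a prime $p\ge5$, the set $\cO_p$ consists of $p+1$ cosets $\cO_1g_i$. The $g_i^{-1}$ send the base vertex of the tree of $\mathrm{PGL}(2,\mathbb Q_p)$ to its $p+1$ neighbours. The operator $T_p\psi=\frac1{p+1}\sum\psi\circ g_i$ has $L^2$ norm at most $2p^{-1/4}$ on $\Gamma(1)$-invariant functions of mean zero \cite{JL,GJ}.
\end{itemize}

\subsection{Equivariant eigenfunctions}
Let $\rho$ be a finite dimensional unitary representation of $\Gamma$, and $w$ a bounded real function on $X$. We write $\mu_1(\rho,w)\le\mu_2(\rho,w)\le\cdots$ for the eigenvalues of $\Delta_\rho-w$, that is, of $\Delta-w$ acting on $\rho$-equivariant maps. They are continuous in $\rho$, and $1$-Lipschitz in $w$ for the sup norm. Neumann bracketing on a fundamental polygon gives
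\begin{equation}\label{weyl}
\#\{k:\mu_k(\rho,w)\le E\}\le C(2+E)\dim\rho\qquad(|w|\le1,\ E\ge-1).
\end{equation}

Suppose that $u$ is equivariant, with $\Delta u=Vu$ and $|u|=1$. Then $u$ is a harmonic map to the sphere and $|du|^2=V$. Its Hopf differential vanishes, since a triangle orbifold carries no nonzero holomorphic quadratic differential. If $V>0$, the map $u$ is therefore a minimal immersion, with induced metric $\frac V2g_{\hh}$ and curvature
\begin{equation}\label{curv}
\kappa=(\Delta\log V-2)/V\,.
\end{equation}

\subsection{Extremal potentials}
For $w$ of mean zero, let $\varphi_w$ be the solution of $\Delta\varphi_w=w$ of mean zero, and put $\Vert w\Vert_*^2=\mean{w\varphi_w}=\mean{|d\varphi_w|^2}$.

\begin{theorem}[\sc Extremal potentials]\label{thm:max}
There are $a_0>0$ and constants $C_m$ with the following property. Whenever $\mu_k(\rho,0)\le\lambda+1$ and $0<a\le a_0$, there is a smooth $w$ of mean zero with
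\[\Vert w\Vert_*\le a,\qquad \Vert w\Vert_{C^m}\le C_m\Vert w\Vert_*^{3/4}\ \text{ for all }m,\qquad\mu:=\mu_k(\rho,w)\ge\mu_k(\rho,0).\]
If $\Vert w\Vert_*<a$, there are $\mu$-eigenfunctions $u_1,\dots,u_l$ of $\Delta_\rho-w$, with $l\le C\dim\rho$, such that $\sum|u_i|^2=1$.
\end{theorem}

\begin{proof}
The set $\mathcal K=\{w:\mean w=0,\ |w|\le1,\ \Vert w\Vert_*\le a\}$ is convex and weak-$*$ compact. The function $\mu_k(\rho,\cdot)$ is weak-$*$ continuous on it. Let $w$ be a maximizer, and $\mathcal E$ the eigenspace of $\mu$.

For each $w'\in\mathcal K$, some nonzero $v\in\mathcal E$ has $\mean{(w'-w)|v|^2}\ge0$. Otherwise all the eigenvalues issuing from $\mu$ would increase in the direction of $w'$. By the minimax theorem, there is an $f$ in the convex hull of $\{|v|^2:v\in\mathcal E,\ \mean{|v|^2}=1\}$ such that $w$ minimizes $\mean{w'f}$ on $\mathcal K$. Write $f=|u|^2$ with $u=(u_1,\dots,u_l)$, $u_i\in\mathcal E$ and $l\le\dim\mathcal E$. Put $e=|du|^2$.

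Lagrange multipliers provide $\nu\ge0$, which vanishes if $\Vert w\Vert_*<a$, and $b\in\mathbb R$, such that $\Theta=f+\nu\varphi_w$ satisfies
\begin{equation}\label{bath}
w=-1\text{ on }\{\Theta>b\},\qquad w=1\text{ on }\{\Theta<b\}.
\end{equation}
Moreover $\Delta f=2(\mu+w)f-2e$, so
\begin{equation}\label{theta}
\Delta\Theta=(2f+\nu)w-2(e-\mu f).
\end{equation}
Elliptic estimates, applied to the scalar products of $u$ with unit vectors, bound $u$ in $C^{1,1/2}$ independently of $\rho$, $k$ and $a$.

We claim that, if $a_0$ is small, then everywhere
\begin{equation}\label{claim}
2f+\nu\ge\max(1,\,4|e-\mu f|).
\end{equation}
Suppose that this fails along a sequence of data with $a\to0$. Then $\nu$ is bounded, $w\to0$ weak-$*$, and $\varphi_w\to0$ uniformly. Since $\mean w=0$, the number $b$ lies in the range of $\Theta$. Along a subsequence, $f$, $e$, $b$ and $\mu$ thus converge uniformly. By \eqref{bath} and the weak convergence of $w$, the limit of $f$ is constant, hence equal to $1$. The equation for $\Delta f$ then shows that $e$ and $\mu$ have the same limit. So \eqref{claim} eventually holds, a contradiction.

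By \eqref{bath}--\eqref{claim}, $\Delta\Theta<0$ on $\{\Theta>b\}$. As $\mean{(\Theta-b)_+\Delta\Theta}\ge0$, this set is empty. So is $\{\Theta<b\}$, for the same reason. Hence $\Theta$ is constant, and $f=1$ when $\nu=0$. In all cases
\[w=2(e-\mu f)/(2f+\nu).\]
A bound on $w$ in $C^{m,1/2}$ gives one on $u$ in $C^{m+2,1/2}$, hence one on $w$ in $C^{m+1,1/2}$, uniformly in $\nu$. So $w$ is uniformly bounded in every $C^m$. Interpolation with $\Vert w\Vert_*$ finishes the proof.
\end{proof}

\begin{definition}
A pair $(\rho,k)$ is \emph{$(\eps,r)$-rigid} if $|\mu_k(\rho,0)-\lambda|\le\eps$, and if every smooth $w$ of mean zero with $\Vert w\Vert_{C^1}\le r$ and $\mu_k(\rho,w)\ge\mu_k(\rho,0)$ satisfies
\[r\Vert w\Vert_*^2\le\eps+\Vert w\Vert_{C^1}^3\,.\]
\end{definition}

\begin{proposition}\label{prop:rigid}
Fix $r>0$, and let $(\rho,k)$ be $(\eps,r)$-rigid with $\eps$ small enough. Then Theorem \ref{thm:max} provides a potential $w$ and a minimal immersion $u=(u_1,\dots,u_l)$ such that $\Vert w\Vert_{C^m}$ and $\Vert\kappa+c\Vert_{C^m}$ are at most $C(m,r)\eps^{1/4}$.
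\end{proposition}

\begin{proof}
Fix $a\le a_0$ with $C_1a^{3/4}\le r$ and $C_1^3a^{1/4}\le r/2$. The potential of Theorem \ref{thm:max} satisfies $\Vert w\Vert_*^2\le2\eps/r<a^2$. Apply \eqref{curv} with $V=\mu+w$.
\end{proof}

For the first eigenvalue, rigidity follows from equidistribution.

\begin{lemma}\label{lem:ground}
Suppose that $|\mu_1(\rho,0)-\lambda|\le\eps$, and that a first eigenfunction $v$ of $\Delta_\rho$ satisfies $|\mean{|v|^2\psi}-\mean\psi|\le\eps\Vert\psi\Vert_{C^1}$ for all $\psi\in C^1(X)$. Then $(\rho,1)$ is $(\eps,r)$-rigid for an absolute $r>0$.
\end{lemma}

\begin{proof}
Let $\Vert w\Vert_{C^1}\le1$, $\varphi=\varphi_w$ and $\psi=e^{2\varphi}(|d\varphi|^2-w)$. The quadratic form of $\Delta-w-\mu_1(\rho,0)$ takes the value $\mean{|v|^2\psi}$ on $e^\varphi v$. If $\mu_1(\rho,w)\ge\mu_1(\rho,0)$, this value is nonnegative, so $\mean\psi\ge-C\eps$. But $\mean\psi=-\mean{e^{2\varphi}|d\varphi|^2}$.
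\end{proof}

\section{The density of states}

In this section $\lambda=\frac14+s^2$ with $s>0$, and $\sigma=\frac12-is$. Let $w$ be a smooth real function on $X$, and consider $\Delta-w$ on $L^2(\hh)$. Its local spectral measure $\nu_{w,x}$ is such that $\int h\,d\nu_{w,x}$ is the value at $(x,x)$ of the kernel of $h(\Delta-w)$. The \emph{integrated density of states} $N_w(E)$ is the mean over $x$ of $\nu_{w,x}((-\infty,E])$.

\begin{theorem}[\sc Second variation]\label{thm:dos}
There is $r>0$ such that, if $\Vert w\Vert_{C^1}\le r$, then $N_w$ is uniformly Lipschitz on $[\lambda-r,\lambda+r]$. Moreover $N_0'(\lambda)>0$, and for such $w$ of mean zero,
\[N_w(\lambda)\ge N_0(\lambda)+r\Vert w\Vert_*^2-C\Vert w\Vert_{C^1}^3\,.\]
\end{theorem}

Since $\lambda$ lies in the continuous spectrum, we cannot use a Neumann series. We solve instead for the logarithm of the Green function, as in Rytov's method in wave propagation. This also shows that the spectrum is absolutely continuous near $\lambda$, a question discussed in \cite{HLMSU}.

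\subsection{The linear problem}
We use the disc model, and put
\[t(x,y)=\cosh^{-2}\tfrac{d(x,y)}2=\frac{(1-|x|^2)(1-|y|^2)}{|1-\bar xy|^2}\,.\]
The outgoing Green function of $\Delta-\lambda$ is
\[G=\tfrac1{2\pi}Q_{\sigma-1}(\cosh d)=t^\sigma\Phi(t),\qquad\text{and}\qquad\im G=\tfrac14\tanh(\pi s)P_{\sigma-1}(\cosh d).\]
Here $P$ and $Q$ are the Legendre functions, and $\Phi$ is a nonzero multiple of ${}_2F_1(\sigma,\sigma;2\sigma;t)$. It is smooth on $[0,1)$, with a logarithmic singularity at $1$. It has no zero, because $G$ and $\bar G$ are independent solutions of the radial equation.

For $o,\xi$ in the closed disc $\overline{\hh}$, let $m_y(o,\xi)$ be their Euclidean distance in the model centred at $y$:
\[m_y(o,\xi)=\frac{|o-\xi|\,(1-|y|^2)}{|1-\bar oy|\,|1-\bar\xi y|}\,.\]
Let $\cB$ be the Banach space of $\Gamma$-invariant Borel functions $F:\overline{\hh}\times\hh\to\mathbb C$ such that, for all $\xi\in\partial\hh$,
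\[|F|\le B,\quad|F(o,y)-F(\xi,y)|\le B\,m_y(o,\xi)^{1/4},\quad|F(\xi,y)-F(\xi,y')|\le B\,d(y,y')^{1/4}.\]
The norm $\Vert F\Vert$ is the least such $B$. The space $\cB$ contains $C^1(X)$. On functions supported in $\{d(o,y)\le2\}$, its norm is equivalent to the sup norm.

The restriction of $F$ to $\partial\hh\times\hh$ is a H\"older function on the unit tangent bundle of $X$. Let $[F]$ be its mean. The geodesic flow mixes H\"older functions exponentially \cite{ratner}. Thickening a circle in the weak stable direction, following Margulis, gives the standard consequence that, for some $b>0$,
\begin{equation}\label{mix}
\Big|\int_0^{2\pi}k(\theta)\big(F(-e^{i\theta},\sqrt{1-t}\,e^{i\theta})-[F]\big)\,d\theta\Big|\le Ct^b\,\Vert k\Vert_{C^1}\Vert F\Vert,
\end{equation}
wherever the disc is centred. We let $b$ decrease from line to line.

\begin{lemma}\label{lem:lin}
For $F\in\cB$ and $o,y\in\hh$, the limit
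\[U_F(o,y)=\lim_{\epsilon\downarrow0}\int_{\hh}G(y,p)\,G(o,p)\,F(o,p)\,t(o,p)^\epsilon\,dp\]
exists, and $(\Delta_y-\lambda)U_F=GF$. Put $S_F=U_F/G$ and $\beta_F=d_yS_F$. If $\Vert F\Vert\le1$, then:
\begin{enumerate}
\item $|U_F|+|S_F|\le C$ where $d(o,y)\le2$;
\item where $d(o,y)\ge1$, the form $\beta_F$ is bounded by $C$ and extends to $o=\xi\in\partial\hh$, with $|\beta_F(o,y)-\beta_F(\xi,y)|\le Cm_y(o,\xi)^{1/4}$;
\item $\beta_F(\xi,\cdot)$ has $C^{1/4}$ norm at most $C$ on unit balls.
\end{enumerate}
\end{lemma}

\begin{proof}
Centre the disc at $y$. Write $t=1-|p|^2$, $\theta=\arg p$, $\tau=1-|o|^2$ and $q=q_o=|1-\bar op|$. Then $t(o,p)=\tau t/q^2$ and $dp=2t^{-2}dt\,d\theta$. Split
\[\Phi(t(o,p))F(o,p)=F_1+F_2,\]
where $F_2$ is the restriction to $\{d(o,p)\le\frac12\}$. Since $t(o,p)\le2m_p(o,\xi)$, we have $\Vert F_1\Vert\le C$.

We start with (2), and justify the passage to the limit afterwards. Differentiating $G(y,p)/G(o,y)$ at $y=0$ gives
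\[\beta_F(o,0)=\int t^{2\sigma}K(o,p)\,(F_1+F_2)(o,p)\,dp,\]
where, with $o$ and $p$ viewed as covectors of $\mathbb R^2$,
\[K(o,p)=\frac{2q^{-2\sigma}}{\Phi(\tau)}\Big[\big(\sigma\Phi(t)+t\Phi'(t)\big)\,p-\Phi(t)\Big(\sigma+\frac{\tau\Phi'(\tau)}{\Phi(\tau)}\Big)\,o\Big].\]
For $d(o,0)\ge1$ and $|p|\ge\frac15$, the bracket is smooth up to the boundary, and it is $O(|p-o|+t+\tau)=O(q)$. Hence $|K|\le C$ there, and moving $(o,p)$ by a Euclidean distance $\delta$ changes $K$ by at most $C\min(1,\delta/q)$. Moreover $Cq$ bounds the angle between $o$ and $p$, so
\begin{equation}\label{ints}
\int\min(1,\delta/q)\,d\theta\le C\delta^{1/2},\qquad\int q^{-1/2}d\theta\le C.
\end{equation}

The term $F_2$ contributes $O(\tau)=O(|o-\xi|)$. On $\{|p|\le\frac15\}$, both $K$ and its derivative in $o$ are $O(1/|p|)$, so the contribution of this region satisfies (2). With $t_0=\frac{24}{25}$, what remains is twice
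\[\int_0^{t_0}t^{-2is}A(o,t)\,\frac{dt}t,\qquad\text{where }A(o,t)=\int K(o,p)F_1(o,p)\,d\theta.\]
Put $A(o,0)=[F_1]\int K(o,e^{i\theta})\,d\theta$. By \eqref{ints}, replacing $K(o,p)$ by $K(o,e^{i\theta})$, and $F_1(o,p)$ by $F_1(-e^{i\theta},p)$, changes $A(o,t)$ by $O(t^{1/4})$. Mollifying $K(o,e^{i\theta})$ at scale $\delta$ costs $O(\delta^{1/2})$, and produces a function of $C^1$ norm $O(1/\delta)$. Taking for $\delta$ a small power of $t$ and applying \eqref{mix}, we obtain
\begin{equation}\label{Adecay}
|A(o,t)-A(o,0)|\le Ct^b.
\end{equation}
The remaining integral is to be read as the bounded quantity
\begin{equation}\label{abel}
\int_0^{t_0}t^{-2is}\big(A(o,t)-A(o,0)\big)\frac{dt}t-\frac{t_0^{-2is}}{2is}A(o,0),
\end{equation}
which also makes sense for $o\in\partial\hh$. Now let $\delta=|o-\xi|$. As $m_p(o,\xi)=\delta t/(q_oq_\xi)$, the estimates \eqref{ints} give
\[|A(o,t)-A(\xi,t)|\le C\delta^{1/2}+C(\delta t)^{1/4}\qquad(0\le t\le t_0).\]
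With \eqref{Adecay}, this shows that the values of \eqref{abel} at $o$ and $\xi$ differ by at most
\[C\delta^{1/2}+C\int_0^{t_0}\big(\min(t^b,\delta^{1/2})+(\delta t)^{1/4}\big)\frac{dt}t\le C\delta^{1/4}.\]
This proves (2). The same argument proves (1), with $K$ replaced by $\tau^\sigma q^{-2\sigma}\Phi(t)$. Here $q$ is bounded below, and the two logarithmic singularities are integrable.

When $d(o,y)$ is bounded, the regularizing factor is $t^\epsilon(\tau/q^2)^\epsilon$, and $(\tau/q^2)^\epsilon\to1$ in $C^1$ of the closed disc. So \eqref{Adecay} holds uniformly in $\epsilon$. The regularized integrals therefore converge, locally boundedly in $y$, to the expressions used above. The differential equation passes to the limit.

Finally, $\Delta S_F=F+2\,d\log G\cdot\beta_F$ is bounded where $d(o,y)\ge1$. Elliptic estimates give (3) after letting $o\to\xi$.
\end{proof}

\subsection{The perturbed Green function}
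Put $n_0=\tanh(\pi s)/4\pi$ and $\cD w(x)=\frac1\pi\im U_w(x,x)$.

\begin{proposition}\label{prop:green}
If $\Vert w\Vert_{C^1}$ is small, then $\nu_{w,x}$ has a continuous and uniformly bounded density on a fixed neighbourhood of $\lambda$. Its value at $\lambda$ is $n_0+\cD w(x)+O(\Vert w\Vert_{C^1}^2)$.
\end{proposition}

\begin{proof}
Let $z\in\mathbb C$ be close to $\lambda$, and put $W=w+z-\lambda$. Let $\psi$ be a smooth function of $d(o,y)$, equal to $0$ for $d\le1$ and to $1$ for $d\ge2$. We look for a solution of $(\Delta-\lambda-W)u=\delta_o$ of the form
\[u=G\,(1+S+\psi R),\qquad S=S_F,\quad R=e^S-1-S.\]
Put $\mathcal L=\Delta-2\,d\log G\cdot d$, so that $\mathcal LS=F$. Write $\beta=\beta_F$; the dot is complex bilinear. Where $d>2$, the equation reads $F=W+\beta\cdot\beta$. Where $d\le2$, it reads
\[F=W+W(S+\psi R)+\psi\big(e^S\beta\cdot\beta-(e^S-1)F\big)-R\,\mathcal L\psi+2(e^S-1)\,d\psi\cdot\beta.\]
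By Lemma \ref{lem:lin}, this has the form $F=W+\mathcal R(W,F)$, where $\mathcal R$ is analytic near the origin of $\cB\times\cB$, takes values in $\cB$, and vanishes to second order. So there is a solution $F=W+O(\Vert W\Vert^2)$, depending continuously on $W$.

Suppose that $\im z>0$. On a large circle centred at $o$ we have $\im(\partial_ru/u)=s+o(1)+O(\Vert F\Vert)>0$. Green's formula gives
\[\im z\int_{2<d<L}|u|^2=\im\int_{d=2}\bar u\,\partial_ru-\im\int_{d=L}\bar u\,\partial_ru,\]
and the right-hand side is bounded above as $L\to\infty$. Thus $u\in L^2$, so $u$ is the resolvent kernel of $\Delta-w$ at $z$. The Poisson integral of $\nu_{w,o}$ at $z$ is therefore
\[\tfrac1\pi\im u(o)=n_0+\tfrac1\pi\im U_F(o,o).\]
It extends continuously to real $z$, and Stieltjes inversion concludes.
\end{proof}

\subsection{Positivity}

\begin{lemma}\label{lem:pos}
For smooth real $w$ of mean zero, $\mean{w\,\cD w}\ge C^{-1}\Vert w\Vert_*^2$.
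\end{lemma}

\begin{proof}
On an eigenfunction of $\Delta$ with eigenvalue $\mu=\omega(1-\omega)>0$, the operator $\cD$ acts by the scalar $h(\mu)=2\int_0^\infty\im(G^2)P_{\omega-1}(\cosh r)\sinh r\,dr$. In the variable $Z=\sinh^2r$,
\[h(\mu)=\int_0^\infty\im(G^2)\ {}_2F_1\big(1-\tfrac\omega2,\tfrac{1+\omega}2;1;-Z\big)\,dZ.\]
The product formula for $Q=Q_{\sigma-1}$, see \cite{durand}, is
\[Q(x)Q(y)=\int_0^\infty Q\big(xy+\sqrt{x^2-1}\sqrt{y^2-1}\cosh u\big)\,du.\]
(Both sides solve Legendre's equation in each variable, and have the same asymptotics at infinity.) Taking $x=y$ and imaginary parts, we get
\[\im(G^2)=\frac{\tanh\pi s}{8\pi}\int_0^\infty{}_2F_1\big(\sigma,1-\sigma;1;-Z\cosh^2\tfrac u2\big)\,du.\]
Denote Euler's function by $\Ga$, and recall that
\[\int_0^\infty Z^{v-1}{}_2F_1(a,b;1;-Z)\,dZ=\frac{\Ga(v)\Ga(a-v)\Ga(b-v)}{\Ga(a)\Ga(b)\Ga(1-v)}.\]
For $0<\operatorname{Re}v<\frac12$, the Mellin transform of $\im(G^2)$ is thus a positive multiple of
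\[\frac{\Ga(v)^2\,\Ga(\sigma-v)\Ga(1-\sigma-v)}{\Ga(1-v)\Ga(v+\frac12)}.\]
Put $\Pi=\Ga(1-\frac\omega2)\Ga(\frac{1+\omega}2)>0$. Mellin inversion, on a line $\operatorname{Re}v$ slightly less than $\frac12$, gives
\[h(\mu)=\frac{C_s}{2\pi i\,\Pi}\int\frac{\Ga(v)\Ga(v-\frac\omega2)\Ga(v-\frac{1-\omega}2)\Ga(\sigma-v)\Ga(1-\sigma-v)}{\Ga(v+\frac12)}\,dv,\]
with $C_s>0$. Barnes' second lemma \cite[\S6.2]{bailey} states that
\[\frac1{2\pi i}\int\frac{\prod_{j=1}^3\Ga(a_j+v)\prod_{k=1}^2\Ga(b_k-v)}{\Ga(e+v)}\,dv=\frac{\prod_{j,k}\Ga(a_j+b_k)}{\prod_j\Ga(e-a_j)}\]
when $e=\sum a_j+\sum b_k$ and the contour separates the two families of poles. Both conditions hold here. Hence, with $C_s'>0$,
\[h(\mu)=C_s'\,\Pi^{-2}\prod_\pm\Ga\big(\tfrac\omega2\pm is\big)\Ga\big(\tfrac{1-\omega}2\pm is\big).\]
Whether $\omega\in(0,1)$ or $\omega\in\frac12+i\mathbb R$, the four factors are conjugate in pairs, so $h(\mu)>0$. By Stirling's formula, $\mu h(\mu)$ has a positive limit at infinity. The lemma follows by expanding $w$ in eigenfunctions.
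\end{proof}

\subsection{Proof of Theorem \ref{thm:dos}}
The first two assertions follow from Proposition \ref{prop:green}. Let $k_{T,\vartheta}(x)$ be the kernel of $e^{-T(\Delta-\vartheta w)}$ on the diagonal. Duhamel's formula gives $\partial_\vartheta\mean{k_{T,\vartheta}}=T\mean{w\,k_{T,\vartheta}}$. By uniqueness of Laplace transforms,
\[\big(N_w(E)-N_0(E)\big)\,dE=\int_0^1\mean{w(x)\,d\nu_{\vartheta w,x}(E)}\,d\vartheta.\]
For $w$ of mean zero, Proposition \ref{prop:green} now yields
\[N_w(\lambda)-N_0(\lambda)=\tfrac12\mean{w\,\cD w}+O(\Vert w\Vert_{C^1}^3),\]
and Lemma \ref{lem:pos} concludes.\qed

\section{Monomial representations}

In this section we construct rigid pairs of polynomial dimension.

\begin{theorem}[\sc Existence of rigid pairs]\label{thm:poly}
There is an absolute constant $A$ with the following property. For every $\lambda>0$ there is $r>0$ such that, for all small $\eps$, there is an $(\eps,r)$-rigid pair $(\rho,k)$ with $\dim\rho\le\eps^{-A}$. Moreover, $\rho$ has finite image and torsion free kernel.
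\end{theorem}

\subsection{Random monomial matrices}
Let $\mathbf F$ be a free group of rank $R$. Let $\pi_d$ be the random representation sending the elements of a basis to independent uniform $d\times d$ permutation matrices, with the nonzero entries replaced by independent uniform phases. We write $\tr$ for the normalized trace.

The next lemma combines the expansion used by Michael Magee and Doron Puder \cite{MP} with the method of Chi-Fang Chen, Jorge Garza-Vargas, Joel Tropp and Ramon van Handel \cite{CGTV}. See \cite{HMT,KT} for earlier polynomial rates on random covers of surfaces.

\begin{lemma}\label{lem:markov}
Let $a=\sum a_\gamma\gamma\in\mathbb C[\mathbf F]$ be supported on words of length at most $\ell$. Suppose that $|\tr\pi(a)|\le1$ for every finite dimensional unitary representation $\pi$. Then $|\mathbb E\tr\pi_d(a)-a_1|\le C_R\,\ell^8d^{-2}$.
\end{lemma}

\begin{proof}
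Let $\gamma\ne1$ be cyclically reduced, and $d\ge\ell$. Expand $\Tr\pi_d(\gamma)$ as a sum over closed paths of indices, and group the paths by the labelled graph that they trace out. A graph contributes to the expectation only if the edges with each label define a partial bijection, and each edge is crossed equally often in both directions.

If such a graph has $v$ vertices and $e_j$ edges with label $j$, it contributes $(d)_v/\prod_j(d)_{e_j}$, in falling factorials. The path does not backtrack, so all degrees are at least $2$, and the graph is not a cycle. Hence $\sum e_j\ge v+1$. It follows that
\[\mathbb E\tr\pi_d(a)-a_1=P(1/d)\prod_{i<\ell}(1-i/d)^{-R},\]
where $P$ is a polynomial of degree at most $q=(R+1)\ell$, and $P(0)=P'(0)=0$.

Letting $d\to\infty$ gives $|a_1|\le1$, so $|P(1/d)|\le2$ for $d\ge\ell$. Let $M=4q^2$. The points $1/d$ are $M^{-2}$-dense in $[0,1/M]$. On this interval, Markov's inequality gives $\Vert P'\Vert_\infty\le2q^2M\Vert P\Vert_\infty$. Hence $\Vert P\Vert_\infty\le4$ and $\Vert P''\Vert_\infty\le Cq^8$. This proves the lemma for $d\ge M$, and it is trivial for $d<M$.
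\end{proof}

\subsection{Traces on a surface}
Fix a torsion free subgroup $\Gamma_0$ of finite index in $\Gamma(1)$, and let $X_0=\Gamma_0\backslash\hh$. Larsen Louder and Michael Magee \cite[Proposition 1.7]{LM} prove that there is a constant $D$ with the following property. For every $L$, there is an epimorphism from $\Gamma_0$ to a free group which is injective on the ball of radius $L$, and maps this ball to words of length at most $CL^D$ in some basis.

\begin{proposition}\label{prop:trace}
There are an integer $m$, and for each $d$ a random representation $\rho_d$ of $\Gamma_0$, pulled back from $\pi_d$ by a homomorphism to a free group, such that
\[\Big|\frac{\mathbb E\Tr h(\Delta_{\rho_d\otimes\pi}-w)}{d\,\dim\pi\,\operatorname{Area}X_0}-\int h\,dN_w\Big|\le C\,d^{-3/2}\Vert h\Vert_{C^m}.\]
Here $h$ is any smooth function supported in $[-2,\lambda+1]$, $w$ is any smooth function on $X$ with $|w|\le1$, and $\pi$ is any finite dimensional unitary representation of $\Gamma_0$. The integer $m$ does not depend on $\lambda$.
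\end{proposition}

\begin{proof}
Assume that $\Vert h\Vert_{C^m}=1$. Cut off the Fourier transform of the even function $h(x^2-1)$ smoothly at frequency $L$, and write the result as $h_L(x^2-1)$. Then
\[|h-h_L|(E)\le CL^{1-m}(2+E)^{-2}\qquad(E\ge-1).\]
By \eqref{weyl} and its analogue for $N_w$, replacing $h$ by $h_L$ changes both terms by $O(L^{1-m})$.

By finite propagation speed, the kernel of $h_L(\Delta-w)$ on $\hh$ vanishes at distances greater than $L$. So for every unitary representation $\rho$ of $\Gamma_0$, the normalized trace of $h_L(\Delta_{\rho\otimes\pi}-w)$ equals $\tr\rho(a)$. Here $a\in\mathbb C[\Gamma_0]$ is independent of $\rho$, is supported in a ball of radius $CL$, and has $a_1=\int h_L\,dN_w$. This trace is bounded, by \eqref{weyl}. Pushing $a$ to the free group and applying Lemma \ref{lem:markov} gives an error $O(L^{8D}d^{-2})$. Take $L=d^{1/(16D)}$ and $m\ge24D+1$.
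\end{proof}

\subsection{Proof of Theorem \ref{thm:poly} for $\lambda>1/4$}
Let $r\le1$ be as in Theorem \ref{thm:dos}. Choose $h_\pm$ with values in $[0,1]$ and $C^m$ norm $O(\eps^{-m})$, such that on $[-1,\infty)$
\[\mathbf 1_{E\le\lambda-2\eps}\le h_-\le\mathbf 1_{E\le\lambda-\eps},\qquad\mathbf 1_{E\le\lambda+\eps}\le h_+\le\mathbf 1_{E\le\lambda+2\eps}.\]
The smooth potentials with $\Vert w\Vert_{C^1}\le r$ have an $\eps$-net for the sup norm of cardinality at most $\exp(C\eps^{-2})$.

Let $\rho'$ be the sum of $\lceil\eps^{-5}\rceil$ independent copies of $\rho_d$, with $d=\lceil\eps^{-m-1}\rceil$. By Proposition \ref{prop:trace} and Hoeffding's inequality, with positive probability the normalized traces of $h_\pm(\Delta_{\rho'}-w)$ are within $C\eps$ of $\int h_\pm\,dN_w$ for all $w$ in the net. This persists if the phases are replaced by close enough roots of unity, which makes the image finite.

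Let $\rho$ be the representation of $\Gamma$ induced from $\rho'$. It has the same eigenvalues, and its kernel lies in $\Gamma_0$. Since $N_w$ is Lipschitz near $\lambda$,
\begin{equation}\label{count}
\Big|\frac{\#\{j:\mu_j(\rho,w)\le\lambda\}}{\dim\rho\,\operatorname{Area}X}-N_w(\lambda)\Big|\le C\eps\qquad\text{whenever }\Vert w\Vert_{C^1}\le r.
\end{equation}

Let $k$ be the first index with $\mu_k(\rho,0)>\lambda$. Applying \eqref{count} to constants and using $N_0'(\lambda)>0$, we get $\mu_k(\rho,0)\le\lambda+C\eps$. If $\mu_k(\rho,w)\ge\mu_k(\rho,0)$, then \eqref{count} gives $N_w(\lambda)\le N_0(\lambda)+C\eps$. By Theorem \ref{thm:dos}, the pair $(\rho,k)$ is $(C\eps,r')$-rigid for some fixed $r'>0$.\qed

\subsection{Proof of Theorem \ref{thm:poly} for $\lambda\le1/4$}
The operator $T_p$ does not increase Lipschitz constants. By (A3) and interpolation, there is thus a prime $p\le C\eps^{-8}$ such that
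\begin{equation}\label{hecke}
\Vert T_p\psi-\mean\psi\Vert_\infty\le\eps\Vert\psi\Vert_{C^1}\qquad\text{for all }\psi\in C^1(X).
\end{equation}
Let $\Gamma'=\Gamma_0\cap\Gamma(p)$, and let $\pi$ be the permutation representation on $\Gamma_0/\Gamma'$. Its dimension is at most $p^3$.

Take $h\ge0$ supported in $(-1,\frac14)$ and equal to $1$ on $[0,\frac14-\frac\eps2]$, with $\Vert h\Vert_{C^m}\le C\eps^{-m}$. Then $\int h\,dN_0=0$. For some $d\le Cp^6\eps^{-2m}$, Proposition \ref{prop:trace} gives $\mathbb E\Tr h(\Delta_{\rho_d\otimes\pi})<1$. So for some value of $\rho_d$, the restriction to $\Gamma'$ has first eigenvalue greater than $\frac14-\frac\eps2$.

We now interpolate, in the spirit of \cite{magee,HP}. When all the phases are deformed to $1$, this eigenvalue moves continuously to $0$. Hence, for some phases which are roots of unity, the restriction $\rho'$ to $\Gamma'$ has first eigenvalue within $\eps$ of $\lambda$. Let $v'$ be a first eigenfunction, with $\mean{|v'|^2}=1$.

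For $g_i$ as in (A3), the group $g_i\Gamma'g_i^{-1}$ lies in $\Gamma$. Transport $\rho'$ to this group, induce to $\Gamma$, and let $\rho$ be the sum over $i$. Then $\rho$ has finite image and torsion free kernel, and has the same first eigenvalue as $\rho'$. The maps $v'\circ g_i^{-1}$, taken with equal weights, define a first eigenfunction $v$ with $\mean{|v|^2\psi}=\mean{|v'|^2\,T_p\psi}$. We conclude by \eqref{hecke} and Lemma \ref{lem:ground}.\qed

\section{Hecke translates of one eigenfunction}

The construction of this section involves no randomness.

\begin{theorem}[\sc Embedded surfaces]\label{thm:emb}
There is $\lambda_0>0$ with the following property. For $0<\lambda\le\lambda_0$ and $T$ large, there is a representation $\rho'$ of $\Gamma$, with finite image and dimension at most $CT^4$, and an equivariant minimal embedding of $\ker\rho'\backslash\hh$ in its unit sphere, such that $\Vert\kappa+c\Vert_{C^k}\le C_k\exp(-T^{0.48})$.
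\end{theorem}

\subsection{The eigenfunction}
We now take $\Gamma_0=\Gamma(M)$ and $X_0=\Gamma_0\backslash\hh$, for a large prime $M$. Say that a function $a$ on $X_0$ \emph{separates} if $(a\circ\gamma)_{\gamma\in\Gamma_0\backslash\Gamma(1)}$ is an embedding of $X_0$. This condition is open in $C^1$.

\begin{lemma}\label{lem:sep}
For $M$ large, there is a real harmonic $1$-form $\theta$ on $X_0$ such that the solutions of $\Delta a=|\theta|^2-\mean{|\theta|^2}$ separate.
\end{lemma}

\begin{proof}
On the disc, put $t=1-|z|^2$ and $\theta_0=2\operatorname{Re}dz$. The form $\theta_0$ is harmonic, and $|\theta_0|^2=t^2=\Delta t$. Both $\theta_0$ and $t$ lie in all the Sobolev spaces $H^j$. Multiply them by a cutoff $\zeta$, supported in a ball that embeds in $X_0$ and whose radius tends to infinity with $M$. Let $\theta$ be the harmonic part of $\zeta\theta_0$.

The nonzero spectra on functions and on $1$-forms agree. So by (A2), $\theta-\zeta\theta_0\to0$ in every $H^j$ as $M\to\infty$. By (A2) again, $a-\zeta t\to0$ in $C^1$, for a suitable choice of the additive constant.

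Suppose that, along a sequence of $M$, two distinct points $x,y$ have the same image. After translating by $\Gamma(1)$, the point $x$ stays in a compact part of the disc. So does $y$, because $a(y)=a(x)$ is bounded below. The limits of $x$ and $y$ are equidistant from each point of $\Gamma(1)\cdot0$, so they coincide. A limit of the directions from $x$ to $y$ is then killed by every $d(t\circ\gamma)$. This is impossible, as the orbit does not lie on a geodesic. The same argument shows that the map is an immersion.
\end{proof}

Fix such $M$ and $\theta$. The Laplacian twisted by the character $\exp(i\tau\int\theta)$ is conjugate to $(d+i\tau\theta)^*(d+i\tau\theta)$. By perturbation theory, its first eigenvalue is $\tau^2\mean{|\theta|^2}+O(\tau^3)$. With $\mean a=0$, the modulus of its normalized first eigenfunction is $1-\tau^2a+O(\tau^3)$ in $C^1$. On any congruence cover of $X_0$, its second eigenvalue is at least $(\sqrt3/4-|\tau|\,\Vert\theta\Vert_\infty)^2$, by (A2) and the min-max principle.

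Let $\lambda$ be small, and put $\eps=\exp(-T^{0.49})$. Choose $\tau$ so that the first eigenvalue is $\lambda$, and approximate the character by one of finite order. We obtain a character $\chi$ of $\Gamma_0$ and a first eigenfunction $v$, with $\mean{|v|^2}=1$, such that:
\begin{itemize}
\item the eigenvalue of $v$ is within $\eps$ of $\lambda$, and less than $1/16$;
\item on all congruence covers of $X_0$, the second eigenvalue is at least $1/8$;
\item $|v|\ge1/2$, and $|v|$ separates, uniformly in $T$.
\end{itemize}

\subsection{A Riemann sum}
Fix a nonzero function $W\ge0$, supported in $(1,2)$ and of Gevrey order $1.01$. Fix a prime $p$ between $300T^2$ and $600T^2$. Consider the cosets $\Gamma_0g_1g_2g_3$, where:
\begin{itemize}
\item $g_1$ runs over $\Gamma_0\backslash\cO_p$, with equal weights;
\item $g_2$ runs over $\cO_1\backslash\cO_m$ for all $m$ prime to $M$, with weight $W(m/T)$;
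\item $g_3$ runs over $\Gamma(1)\backslash\Gamma$, with equal weights.
\end{itemize}
Let $\cG\subset\mathrm{PSL}(2,\mathbb R)$ be the union of the cosets of positive weight. The weights define a probability measure $(\omega_g)$ on $\Gamma_0\backslash\cG$, which is invariant under right multiplication by $\Gamma$.

\begin{lemma}\label{lem:poisson}
For $T$ large, $|\Gamma_0\backslash\cG|\le CT^4$ and $\big|\sum_g\omega_g|v(gx)|^2-1\big|\le\eps$ for all $x$.
\end{lemma}

\begin{proof}
Let $\psi$ be the average over $g_1$ of $|v\circ g_1|^2-1$. It is $\Gamma(1)$-invariant and has mean zero. Since $v$ is a bounded eigenfunction on $\hh$, the function $\psi$ is real analytic with bounds independent of $T$.

Choose $\zeta\ge0$ on $\hh$, compactly supported and of Gevrey order $1.01$, whose $\Gamma(1)$-translates sum to $1$. For $x$ in a compact fundamental domain, the weighted sum of the $\psi(g_2x)$ equals
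\[\frac12\sum_{g\in\cO,\ M\nmid\det g}\Psi(g/\sqrt T),\qquad\text{where }\Psi(g)=W(\det g)\,(\zeta\psi)(gx).\]
The function $\Psi$ on $M_2(\mathbb R)$ is Gevrey and compactly supported, uniformly in $T$ and $x$. Its integral vanishes, because Lebesgue measure is $\mathrm{SL}(2,\mathbb R)$-invariant and $\mean\psi=0$. Its Fourier transform is $O(\exp(-|\xi|^{0.99}))$.

The sum runs over finitely many cosets of the lattice $M\cO$. By Poisson summation, it is $O(T^2\exp(-T^{0.495}/C))$. The same formula with $\psi=1$ shows that the total weight of the $g_2$ is comparable to $T^2$. Counting lattice points in the same way, their number is $O(T^2)$. There are $O(p)$ choices for $g_1$ and $g_3$.
\end{proof}

Let $\rho$ be the representation of $\Gamma$ by right translations on
\[\{\xi:\cG\to\mathbb C\ \mid\ \xi(\gamma g)=\chi(\gamma)\xi(g)\text{ for all }\gamma\in\Gamma_0\}.\]
It has finite image. It splits into \emph{blocks}, one for each double coset $\Gamma_0g\Gamma$. On a block, $\Delta_\rho-w$ is the operator $\Delta_\chi-w\circ g^{-1}$ on the congruence cover $(\Gamma_0\cap g\Gamma g^{-1})\backslash\hh$, whose area is $O(T^4)$.

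Thus $(\sqrt{\omega_g}\,v\circ g)_g$ is a first eigenfunction of $\Delta_\rho$. By Lemmas \ref{lem:poisson} and \ref{lem:ground}, the pair $(\rho,1)$ is $(\eps,r)$-rigid. Proposition \ref{prop:rigid} gives a potential $w=O(\eps^{1/4})$ and a minimal immersion with the required curvature.

The first eigenvalue of each block is simple. Adding up the weights block by block, we may therefore take the immersion to be a single first eigenfunction $u=(u_g)_{g\in\cG}$ of $\Delta_\rho-w$. Call $g$ \emph{active} if $u_g\not\equiv0$, and let $\rho'$ be the sum of the active blocks. By the spectral gap and elliptic estimates, for each active $g$ there is a constant $z_g\neq0$ with
\begin{equation}\label{close}
\Vert u_g/z_g-v\circ g\Vert_{C^1}\le CT^2\Vert w\Vert_\infty\le\eta:=\exp(-T^{0.48}).
\end{equation}

\subsection{Proof of Theorem \ref{thm:emb}}
It remains to prove injectivity. Suppose that $u(x)=u(y)$.

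\emph{Step 1.} Write an active element as $g_1g'$, where $g'=g_2g_3$ is represented in $\cO$ with determinant at most $12T$. We claim that some $\gamma'\in\Gamma_0\cap\Gamma(p)$ satisfies $d(\gamma'g'x,g'y)\le C\eta$.

Since $\det g_2$ is prime to $Mp$, strong approximation shows that $\Gamma(\det g_2)$ acts transitively on $\Gamma_0\backslash\cO_p$. This group lies in $g'\Gamma g'^{-1}$, so all of $\cO_pg'$ is active. By \eqref{close}, and because $|v|$ separates, the points $g_ig'x$ and $g_ig'y$ are $C\eta$-close in $X_0$ for each $g_i$ of (A3). So some $h_i\in g_i^{-1}\Gamma_0g_i$ satisfies $d(h_ig'x,g'y)\le C\eta$.

Lift the $h_i$ to matrices of determinant $1$. The matrices $k_i=p^2h_1^{-1}h_i$ lie in $\cO_{p^4}$, and move $g'x$ by at most $C\eta$. Conjugating by $\Gamma(1)$, we may assume that $g'x$ lies in a fixed compact set. The $k_i$ then have size $O(p^2)$, and lie within $O(p^2\eta)$ of the real plane of matrices fixing $g'x$. In a basis of $\cO$, the $3\times3$ minors of any three of them are integers of size $O(p^6\eta)$, so they vanish.

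As $k_1$ is scalar, all the $k_i$ lie in one quadratic field. Their traces are integers of modulus less than $2p^2+1$, so this field may be taken imaginary. It contains at most $30$ integers of norm $p^4$. Hence three of the $h_i$ are equal to the same element $\gamma'$.

This element fixes three neighbours of the base vertex in the tree at $p$. It is therefore integral at $p$, and congruent to $\pm1$ modulo $p$. It is integral at all other primes, and congruent to $\pm1$ modulo $M$. The claim follows.

\emph{Step 2.} The element $h=g'^{-1}\gamma'g'$ does not depend on $g'$. Indeed, let $\tilde h$ be obtained from another $\tilde g'$, and put $D=\det g'\det\tilde g'<p/2$. The matrix $k=Dh^{-1}\tilde h$ lies in $\mathbb Z+p\cO$, has determinant $D^2$, and moves $x$ by at most $C\eta$. So $|\Tr k|\le2D$. The discriminant $(\Tr k)^2-4D^2$ is divisible by $p^2$ and has modulus less than $p^2$, so it vanishes. In a division algebra, this forces $k$ to be scalar.

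\emph{Step 3.} Thus $d(hx,y)\le C\eta$, and $h$ lies in the intersection $\Lambda$ of the groups $g^{-1}\Gamma_0g$ over all active $g$. The group $\Lambda$ is commensurable with $\Gamma$ and normalized by it. By the maximality in (A1), $\Lambda\subset\Gamma$. Equivariance now gives $u_g(hx)=\chi(ghg^{-1})u_g(x)$ for active $g$.

In particular, the functions $|u_g|$ agree at the nearby points $hx$ and $y$. By \eqref{close}, these functions embed all balls of some fixed radius, so $y=hx$. As the active $u_g$ have no zeros, $\chi(ghg^{-1})=1$ for all active $g$. This means that $h\in\ker\rho'$. Finally, $\ker\rho'\subset\Lambda$ is torsion free, so $u$ embeds the closed surface $\ker\rho'\backslash\hh$.\qed

\section{Proof of Main Theorem}

\subsection{Existence}
Apply Proposition \ref{prop:rigid} to the pair given by Theorem \ref{thm:poly}. We get a minimal immersion of the closed surface $\ker\rho\backslash\hh$ in a sphere of dimension at most $C\eps^{-2A}$, with $\Vert\kappa+c\Vert_{C^k}\le C_k\eps^{1/4}$. Take $\eps=n^{-1/(3A)}$, and include this sphere totally geodesically in $\bfS^n$. This proves the first item, with $\alpha=1/(12A)$.

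For the second item, put $c_0=2/\lambda_0$, and apply Theorem \ref{thm:emb} with $T$ a small multiple of $n^{1/4}$. The bound follows since $0.48/4>1/9$. In both cases the finite image of $\Gamma$ acts on the surface, with quotient $X$.

\subsection{An effective form of Bryant's theorem}
We follow the algebraic scheme of \cite{bryant}, keeping track of the errors. Suppose that a closed minimal surface in $\bfS^n$ has $|\kappa+c|\le\delta=\exp(-n^2)$. Uniformizing it, we obtain $u:\hh\to\bfS^n$ with $\Delta u=Vu$. The maximum principle applied to \eqref{curv} gives $|V-\lambda|\le C\delta$.

On a small ball of fixed radius, let $v$ be the solution of $\Delta v=\lambda v$ with the same boundary values as $u$. Then $|v-u|\le C\delta$. The map $v$ has a bounded holomorphic extension to a fixed complex neighbourhood of the centre. These bounds are independent of $n$, as one sees by pairing with unit vectors. By the two-constants theorem, $v\cdot v-1=O(\delta^b)$ on a smaller complex neighbourhood, for some fixed $b>0$.

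Lift $v$ to the frame bundle, and fix a frame over the centre. Let $Z$ and $\bar Z$ be the raising and lowering vector fields, normalized so that
\[Z\bar Z^jv=-c_j\bar Z^{j-1}v,\qquad c_j=\lambda+j(j-1).\]
Call a function \emph{negligible} if it is a linear combination of words of length $O(n^{7/4})$ in $Z,\bar Z$ applied to $v\cdot v-1$, with coefficients of total size $\exp(o(n^2))$. By Cauchy's estimates, a word of length $\ell$ contributes at most $(C\ell)^\ell\delta^b$. So negligible functions are $O(\delta^{b/2})$ at the chosen frame.

Put $A_j=c_1\cdots c_j$, so that $A_j\le C\,j!^2$. Put $p_{d,j}=Z^{j+d}v\cdot\bar Z^jv/A_j$. All indices below are $O(n^{7/4})$. For $d,j\ge1$, Leibniz' rule gives
\begin{equation}\label{rec}
p_{d,j}=p_{d,j-1}+Zp_{d-1,j},\qquad p_{0,j}=p_{0,j-1}+c_j^{-1}Z\,\overline{p_{1,j-1}}.
\end{equation}
We have $p_{0,0}=v\cdot v$ and $p_{1,0}=\frac12Z(v\cdot v)$. By induction, $p_{0,j}-1$ and $p_{1,j}$ are negligible. In particular $|Z^jv|\le C\,j!$ at the chosen frame.

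Iterating the first relation of \eqref{rec}, we find, up to a negligible term,
\[p_{d,j}=\sum_{e=2}^d\binom{j-1+d-e}{d-e}Z^{d-e}(Z^ev\cdot v).\]
By Leibniz' rule, $|Z^{d-e}(Z^ev\cdot v)|\le C(d-e)!\,d^{e+1}$ at the chosen frame.

Consider there the vectors $\mathbf e_j=Z^jv/\sqrt{A_j}$ of $\mathbb C^{n+1}$. They have norm $1+o(1)$. We have $\sqrt{c_{j+1}\cdots c_{j+d}}\ge j(j+1)\cdots(j+d-1)$. Hence, for $j\ge2d$,
\[|\mathbf e_{j+d}\cdot\bar{\mathbf e}_j|=\frac{|p_{d,j}|}{\sqrt{c_{j+1}\cdots c_{j+d}}}\le Cd\sum_{e\ge2}\Big(\frac dj\Big)^e+O(\delta^{b/2})\le\frac{Cd^3}{j^2}\,.\]

Let $D=4(n+1)$, and take $D$ consecutive vectors $\mathbf e_j$, starting at a large multiple of $D^{7/4}$. The off-diagonal entries of their Gram matrix $H$ have modulus at most $D^{-1/2}$. Therefore
\[n+1\ge\operatorname{rank}H\ge\frac{(\Tr H)^2}{\Tr H^2}\ge\big(\tfrac12-o(1)\big)D,\]
which is false for large $n$. This proves the third item.\qed

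\begin{thebibliography}{99}

\bibitem{ALRT} M.~Ancona, F.~Labourie, A.~Roig-Sanchis and J.~Toulisse. Minimal surfaces with negative curvature in large dimensional spheres. arXiv preprint, October 2025.

\bibitem{bailey} W.~N. Bailey. \emph{Generalized hypergeometric series}. Cambridge University Press, 1935.

\bibitem{bryant} R.~L. Bryant. Minimal surfaces of constant curvature in $S^n$. \emph{Trans. Amer. Math. Soc.}, 290:259--271, 1985.

\bibitem{caniato} R.~Caniato. Negatively curved minimal surfaces in the round four-sphere. arXiv:2610.12238.

\bibitem{CGTV} C.-F. Chen, J.~Garza-Vargas, J.~A. Tropp and R.~van Handel. A new approach to strong convergence. arXiv:2405.16026.

\bibitem{durand} L.~Durand, P.~M. Fishbane and L.~M. Simmons. Expansion formulas and addition theorems for Gegenbauer functions. \emph{J. Math. Phys.}, 17:1933--1948, 1976.

\bibitem{elkies} N.~D. Elkies. Shimura curve computations. In \emph{Algorithmic number theory}, Lecture Notes in Comput. Sci. 1423, 1--47. Springer, 1998.

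\bibitem{EM} A.~El Soufi and N.~Moukadem. Critical potentials of the eigenvalues and eigenvalue gaps of Schr\"odinger operators. arXiv:math/0506195.

\bibitem{GJ} S.~Gelbart and H.~Jacquet. A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 11:471--542, 1978.

\bibitem{HMT} W.~Hide, D.~Macera and J.~Thomas. Spectral gap with polynomial rate for random covering surfaces. arXiv:2505.08479.

\bibitem{HP} W.~Hide and B.~Petri. Limit points of uniform arithmetic bass notes. arXiv:2412.15111.

\bibitem{HLMSU} K.~Hippi, F.~Lequen, S.~Mikkelsen, T.~Sahlsten and H.~Uebersch\"ar. Quantum mixing for Schr\"odinger eigenfunctions in Benjamini--Schramm limit. arXiv:2604.21582.

\bibitem{JL} H.~Jacquet and R.~P. Langlands. \emph{Automorphic forms on $\mathrm{GL}(2)$}. Lecture Notes in Math. 114. Springer, 1970.

\bibitem{KS} M.~Karpukhin and D.~Stern. Existence of harmonic maps and eigenvalue optimization in higher dimensions. arXiv:2207.13635.

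\bibitem{KT} E.~Kim and Z.~Tao. Polynomial bounds for eigenfunctions and eigenvalues on random covers of hyperbolic surfaces. arXiv:2603.01127.

\bibitem{LM} L.~Louder and M.~Magee, with an appendix by W.~Hide and M.~Magee. Strongly convergent unitary representations of limit groups. \emph{J. Funct. Anal.}, 288:110803, 2025. arXiv:2210.08953.

\bibitem{magee} M.~Magee. The limit points of the bass notes of arithmetic hyperbolic surfaces. arXiv:2403.00928.

\bibitem{MP} M.~Magee and D.~Puder. Surface words are determined by word measures on groups. \emph{Israel J. Math.}, 241:749--774, 2021.

\bibitem{nad} N.~Nadirashvili. Berger's isoperimetric problem and minimal immersions of surfaces. \emph{Geom. Funct. Anal.}, 6:877--897, 1996.

\bibitem{ratner} M.~Ratner. The rate of mixing for geodesic and horocycle flows. \emph{Ergodic Theory Dynam. Systems}, 7:267--288, 1987.

\bibitem{selberg} A.~Selberg. On the estimation of Fourier coefficients of modular forms. \emph{Proc. Sympos. Pure Math.}, 8:1--15, 1965.

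\bibitem{sing} D.~Singerman. Finitely maximal Fuchsian groups. \emph{J. London Math. Soc.}, 6:29--38, 1972.

\bibitem{song} A.~Song. Random harmonic maps into spheres. arXiv:2402.10287.

\bibitem{yau} S.-T. Yau. Problem section. In \emph{Seminar on differential geometry}. Princeton University Press, 1982.

\end{thebibliography}

\end{document}
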